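\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Binary cubic forms with one prime variable]{The divisor problem for binary cubic forms with one prime variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an irreducible integral binary cubic form. We show that the expected asymptotic formula for $\sum_{x\le X}\tau(|F(x,y)|)$ holds, with a power saving, for all but $O(X^{1-\delta})$ integers $y\le X$. In particular, we evaluate the divisor sum of $F(x,p)$ with $p$ running over the primes.
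\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\tau$ be the divisor function and let $g\in\Z[x]$ be irreducible. Erd\H{o}s~\cite{E} proved that $\sum_{x\le X}\tau(|g(x)|)$ has order $X\log X$. For quadratic polynomials, Hooley~\cite{H1} obtained an asymptotic formula with a power saving. To our knowledge, no asymptotic formula is known for any irreducible cubic. The values then have size $X^3$, so divisors up to $X^{3/2}$ must be counted, and these moduli are far larger than the number of terms.

A second variable makes the problem more tractable. Greaves~\cite{G} evaluated $\sum_{x,y\le X}\tau(|F(x,y)|)$ for irreducible binary cubic forms $F$. Daniel~\cite{D} treated quartic forms, and Browning~\cite{B} treated reducible cubic forms. Recent work deals with $x^4+y^4$ \cite{LP} and $xy^2+1$ \cite{GM}. The arguments of Greaves and Daniel count points of lattices in the $(x,y)$-plane, and so need both variables to run over intervals.

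Suppose instead that $y$ is prime, as in the Titchmarsh divisor problem, or that it carries an arbitrary weight. For quadratic forms this situation is well understood. Fouvry and Iwaniec~\cite{FI} showed that $x^2+y^2$ keeps an essentially optimal level of distribution under any weight on $y$. Li~\cite{L} evaluated the divisor sum of $p^2+q^2+1$ over primes $p,q$. Guria, Sharma and Singh~\cite{GSS} count points on quadric surfaces with an arbitrary weight on one coordinate. For forms of higher degree, the best result we know is due to Irving~\cite{I}, who showed that the values $F(x,p)$ with $x,p\le X$ have level of distribution $X^{4/3-\ve}$. This is short of the level $X^{3/2}$ that the divisor problem for a cubic form requires.

In this paper we solve that problem. Let $F\in\Z[x,y]$ be a binary cubic form, irreducible over $\Q$. For a positive integer $y$ put
\[
S(y;X)=\sum_{1\le x\le X}\tau(|F(x,y)|).
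\]
Let $\varrho_y(m)$ be the number of $x\bmod m$ with $m\mid F(x,y)$, and define $c_1(y)>0$ and $c_0(y)$ by the Laurent expansion
\[
Z_y(s)=\sum_{m\ge1}\frac{\varrho_y(m)}{m^s}=\frac{c_1(y)}{s-1}+c_0(y)+\cdots
\]
at $s=1$. The hyperbola method predicts that $S(y;X)$ is close to
\[
M(y;X)=\int_0^X\bigl(c_1(y)\log|F(x,y)|+2c_0(y)\bigr)\,dx.
\]
Our main result is

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ such that, for every irreducible binary cubic form $F\in\Z[x,y]$,
\[
\sum_{1\le y\le X}|S(y;X)-M(y;X)|\ll_F X^{2-\delta}.
\]
\end{theorem}

Thus $S(y;X)=M(y;X)+O(X^{1-\delta/2})$ for all but $O(X^{1-\delta/2})$ integers $y\le X$. For example, the divisor problem is solved for almost all members of the one-parameter family $x^3+2y^3$. Because of the absolute values, $y$ may be given any bounded weight, or be confined to any set with at least $X^{1-\delta/2}$ elements. For the primes we obtain

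\begin{corollary}\label{primes}
With $c_i=c_i(1)$ and some absolute $\delta>0$, we have
\[
\sum_{p\le X}\sum_{x\le X}\tau(|F(x,p)|)=\sum_{p\le X}\int_0^X\bigl(c_1\log|F(x,p)|+2c_0\bigr)\,dx+O_F(X^{2-\delta}).
\]
In particular, the left side is $3c_1X^2+O_F(X^2/\log X)$.
\end{corollary}

\begin{remark}
The constant $\delta$ is effective but small, and we have not optimised it. Theorem~\ref{main} says nothing about a prescribed value of $y$. Our method also does not allow both variables to be prime.
\end{remark}

We close the introduction with an outline of the proof, which is elementary. Suppose that $f(T)=F(T,1)$ is monic, and let $K$ be the field generated by one of its roots. Poisson summation in $x$ leads to sums of the shape
\[
U(y)=\sum_{d\asymp D}\ \sum_{f(\nu)\equiv0\bmod d}\ \sum_{h}\widehat w\Bigl(\frac{Xh}{d}\Bigr)e\Bigl(\frac{h\nu y}{d}\Bigr),\qquad D\ll X^{3/2},
\]
with $h$ coprime to $d$. We need to save a power of $X$ over the bound $\sum_{y\le X}|U(y)|^2\ll D^2X$.

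The points $(h/d,h\nu/d,h\nu^2/d)$ are the coordinates of fractions in $K$, whose denominators $\alpha$ have norm about $D$. Such descriptions of cubic roots go back to Hooley~\cite{H2}; see also Welsh~\cite{W}. As in Huxley's large sieve for number fields~\cite{Hu}, these fractions are $D^{-2/3}$-separated. This gives the bound $D^{8/3}X^\ve$, which fails exactly at $D=X^{3/2}$.

At that point we insert a factor $e(h\nu^2z/d)$ and average over $|z|\le X/L$ as well as over $y$, where $L$ is a small power of $X$. This use of positivity is related to van der Corput's inequality, and to its dynamical form in work of Venkatesh~\cite{V}. It saves a factor $L$ on the diagonal. In return, we must find cancellation among pairs of nearby fractions.

Let the denominators of such a pair be $\alpha,\alpha'$, and let the difference be $\gamma/\alpha\alpha'$, so that $\gamma$ is small. The main point of the paper is that the pairs are parametrised by an equation
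\[
h\alpha'=\lambda\alpha+\gamma Q(\alpha),
\]
where $Q$ is a fixed ternary quadratic form. We read this as a congruence modulo $h$. When $D=X^{3/2}$, the coordinates of $\alpha$ and $\lambda$ run over ranges of length $X^{1/2}$, which is also the size of $h$. The sum over $(\alpha,\lambda)$ is therefore essentially complete, and can be replaced by an integral. The integral is small because $\int\widehat w=w(0)=0$.

\subsection*{Notation}
We write $e(t)=e^{2\pi it}$ and $\widehat g(v)=\int g(u)e(-u\cdot v)\,du$. The number of distinct prime factors of $n$ is $\omega(n)$, and $m\mid n^\infty$ means that every prime factor of $m$ divides $n$. We use without comment the divisor bound, and the fact that there are $O((nX)^\ve)$ integers $m\le X$ with $m\mid n^\infty$. Implied constants may depend on $F$ and $\ve$, but exponents written $O(1)$ are absolute. We assume throughout that $X$ is large.

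\section{Preliminaries}

\subsection{The cubic order}
We may assume that $a_0=F(1,0)$ is positive. The polynomial $f(T)=a_0^2F(T/a_0,1)$ is monic, integral and irreducible. Let $\theta$ be a root, and put
\[
K=\Q(\theta),\qquad \cO=\Z[\theta],\qquad \cO_p=\cO\otimes\Z_p,\qquad K_\infty=K\otimes\R .
\]
We identify $\cO$ with $\Z^3$, and $K_\infty$ with $\R^3$, by the basis $1,\theta,\theta^2$. The conjugates of $\alpha$ are denoted by $\alpha^{(i)}$, the largest of their moduli by $|\alpha|$, and their product by $N\alpha$.

Let $\ell(\xi)$ be the coefficient of $\theta^2$ in $\xi$, and put $\ell_i(\xi)=\ell(\xi\theta^i)$ for $i=0,1,2$. The matrix $(\ell(\theta^{i+j}))$ is unimodular. Hence $\xi\in\cO$ if and only if all $\ell_i(\xi)$ are integers, and similarly for $\cO_p$. The lattice $\cO_0=\Z+\Z\theta$ is mapped onto $\{0\}\times\Z^2$ by $(\ell_0,\ell_1,\ell_2)$, and $1$ is mapped to $(0,0,1)$.

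By the Cayley--Hamilton theorem, $\alpha^\#=N\alpha/\alpha$ is given by three integral quadratic forms in the coordinates of $\alpha$. We set
\[
Q(\alpha)=\ell(\alpha^\#).
\]

Choose an invertible integral ideal in each class of the finite group $\operatorname{Pic}(\cO)$. Let $\Delta$ be the product of their norms with $a_0|\operatorname{disc}f|$. Ideals coprime to $\Delta$ are invertible and factor uniquely into primes. For one of the chosen ideals $\fc$, of norm $c$, define
\[
\cC=\{\alpha\in\fc:\ N\alpha>0,\ (N\alpha/c,\Delta)=1\}.
\]
For $\alpha\in\cC$ we write $\fd=\alpha\fc^{-1}$ and $d=N\alpha/c$, and we use $\fd',d'$ in the same way for $\alpha'$. Then $\fd$ is an integral ideal of norm $d$. It equals $\alpha\cO_p$ locally at $p\nmid\Delta$, and $\cO_p$ at $p\mid\Delta$.

Every ideal coprime to $\Delta$ arises in this way for exactly one $\fc$, and determines $\alpha$ up to a unit of norm $1$. By Dirichlet's unit theorem there is a smooth function $V\ge0$ on $\{N\alpha>0\}$, homogeneous of degree $0$ and compactly supported on $\{N\alpha=1\}$, such that
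\begin{equation}\label{units}
\sum_{\epsilon\in\cO^\times,\ N\epsilon=1}V(\epsilon\alpha)=1.
\end{equation}
We put $V=0$ elsewhere. If $V(\alpha)\ne0$, then all conjugates of $\alpha$ have modulus $\asymp d^{1/3}$. Each $\fd$ corresponds to $O(1)$ such $\alpha$.

Let $n(\alpha)$ be the index in $\cO/\fd$ of the subgroup generated by $1$. The ideals with $n(\alpha)=1$ are exactly the ideals $(d,\theta-\nu)$ with $(d,\Delta)=1$ and $f(\nu)\equiv0\bmod d$, and each determines $\nu\bmod d$.

\begin{lemma}\label{cyclic}
Let $r$ be square-free and coprime to $\Delta$. For $\alpha\in\cC$ we have $r\mid n(\alpha)$ if and only if $r\mid\alpha^\#$. The proportion of $\alpha\in\cO/r\cO$ with $r\mid\alpha^\#$ is at most $3^{\omega(r)}r^{-2}$. Moreover,
\[
\sum_{\substack{\alpha\in\cC,\ V(\alpha)\neq0\\ d\le2D}}n(\alpha)\ll D^{1+\ve}.
\]
\end{lemma}

\begin{proof}
The least positive integer in $\fd$ is $d/n(\alpha)$. So a prime $p\nmid\Delta$ divides $n(\alpha)$ if and only if $d/p\in\alpha\cO_p$. Since $d/\alpha=\alpha^\#/c$, this gives the first claim.

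If $p\mid\alpha^\#$, then two of the three conjugates of $\alpha$ over $\overline{\mathbf F}_p$ vanish. This confines $\alpha\bmod p$ to three lines, which proves the second claim.

At most $\tau(m)^3$ ideals coprime to $\Delta$ contain a given positive integer $m$. The last sum is therefore $\ll D\sum_{m\le2D}\tau(m)^3/m$.
\end{proof}

We call $\xi\in K$ a \emph{primitive fraction of modulus $d$} if $(d,\Delta)=1$ and
\[
\ell_i(\xi)\equiv t\nu^i/d\pmod 1\qquad(i=0,1,2)
\]
for some $t$ coprime to $d$ and some root $\nu$ of $f$ modulo $d$. In that case
\begin{equation}\label{char}
\ell(\mu\xi)\equiv t\mu(\nu)/d\pmod1\qquad\text{for all }\mu=\mu(\theta)\in\cO.
\end{equation}
It follows that $\mu\xi\in\cO$ if and only if $\mu\in(d,\theta-\nu)$.

\begin{lemma}\label{spacing}
In the coordinates $\ell_0,\ell_1,\ell_2$, a box with sides $s_0,s_1,s_2$ contains $\ll\prod_i(1+s_iD^{2/3})$ primitive fractions of modulus at most $2D$.
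\end{lemma}

\begin{proof}
Let $\xi\ne\xi'$ be two such fractions. There are non-zero $\alpha,\alpha'\in\cO$ of norm $O(D)$ with $\alpha\xi,\alpha'\xi'\in\cO$. Then $\alpha\alpha'(\xi-\xi')$ is a non-zero element of $\cO$. Hence $|N(\xi-\xi')|\gg D^{-2}$, and so $|\xi-\xi'|\gg D^{-2/3}$.
\end{proof}

\subsection{Polynomial congruences}
Konyagin~\cite{K} proved that an integral polynomial of degree $n$, whose content is coprime to $m$, has $O_n(m^{1-1/n})$ roots modulo $m$. On dividing a general polynomial and $m$ by their greatest common factor, we obtain the following.

\begin{lemma}\label{kon}
An integral polynomial of degree $n$ with leading coefficient $a$ has $O_n(|a|^{1/n}m^{1-1/n})$ roots modulo $m$. In particular, $\varrho_y(m)\ll m^{2/3}$ uniformly in $y$.
\end{lemma}

Write $\varrho(d)$ for the number of roots of $f$ modulo $d$. If $(d,\Delta y)=1$, then $d\mid F(x,y)$ if and only if $a_0x\equiv\nu y\bmod d$ for one of these roots $\nu$, which is unique. In this case $\varrho_y(d)=\varrho(d)\le3^{\omega(d)}$.

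Fix a smooth function $\phi:(0,\infty)\to[0,1]$ that vanishes on $[2,\infty)$ and satisfies $\phi(t)+\phi(1/t)=1$. Then
\begin{equation}\label{hyp}
\tau(n)=2\sum_{m\mid n}\phi(m/\sqrt n).
\end{equation}

\begin{lemma}\label{series}
We have $c_1(y)>0$ and $c_i(y)\ll y^\ve$. For primes $p$ we have $c_i(p)=c_i(1)+O(p^{-1/4})$. For $Y\ge1$,
\[
2\sum_m\frac{\varrho_y(m)}{m}\phi(m/\sqrt Y)=c_1(y)\log Y+2c_0(y)+O(y^\ve Y^{-1/8}).
\]
\end{lemma}

\begin{proof}
Consider the Euler product of $Z_y(s)/\zeta_K(s)$ for $\Re s\ge3/4$. The factor at $p\nmid\Delta y$ is $1+O(p^{-3/2})$, because $\varrho(p)$ is the number of primes of degree one above $p$. The other factors are $O(1)$, by Lemma~\ref{kon}. So the product is holomorphic and $O(y^\ve)$ there, and it is positive at $s=1$. This proves the first assertion.

For large $p$ and $|s-1|\le1/12$, Lemma~\ref{kon} also gives $Z_p(s)=Z_1(s)(1+O(p^{-1/4}))$. Cauchy's formula yields the second assertion.

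Finally, let $\widetilde\phi$ be the Mellin transform of $\phi$. The function $s\widetilde\phi(s)$ is entire and even, equals $1$ at $s=0$, and decays rapidly in vertical strips. We express the sum as the integral of $2Z_y(1+s)\widetilde\phi(s)Y^{s/2}/2\pi i$ over $\Re s=1$, and move the line to $\Re s=-1/4$.
\end{proof}

\section{Setting up the mean square}

\subsection{A large sieve inequality}
Let $2\le P\le X$ and $1/2\le D\le PX^{3/2}$. Let $q,j$ be integers with $1\le q\le P$. Consider the triples $(d,\nu,h)$ with
\[
D\le d\le2D,\qquad(d,q\Delta)=1,\qquad f(\nu)\equiv0\bmod d,
\]
\[
0<|h|\le qdP/X,\qquad(h,d)=1,\qquad h\equiv jd\bmod q,
\]
where $\nu$ is taken modulo $d$. Put
\[
\kappa=\frac h{qd},\qquad t=\frac{h-jd}q,\qquad H=\frac{2qDP}X .
\]
Then $|h|\le H$ and $t\equiv h\overline q\bmod d$. To each triple we attach the primitive fraction $\xi$ with data $(d,\nu,t)$ that satisfies
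\[
\ell_0(\xi)=t/d=\kappa-j/q .
\]
It is well defined modulo $\cO_0$, and it determines the triple. Let $\Xi\subset K/\cO_0$ be the set of these fractions, so that $\#\Xi\ll X^\ve DH$. Given coefficients $b(\xi)$, define
\[
U(y)=\sum_{\xi\in\Xi}b(\xi)e(y\ell_1(\xi))=\sum_{\xi\in\Xi}b(\xi)e\Bigl(\frac{h\overline q\nu y}d\Bigr).
\]

Fix a smooth even real function $\Omega$, supported in $[-1,1]$, with $\widehat\Omega\ge0$ everywhere and $\widehat\Omega\ge1$ on $[-1,1]$. For $1\le L\le X$, positivity gives
\[
\sum_{|y|\le X}|U(y)|^2\le\sum_{y,z\in\Z}\widehat\Omega\Bigl(\frac yX\Bigr)\widehat\Omega\Bigl(\frac{Lz}X\Bigr)\Bigl|\sum_{\xi}b(\xi)e(y\ell_1(\xi)+z\ell_2(\xi))\Bigr|^2 .
\]
Expanding the square and applying Poisson summation in $y$ and $z$, we get
\begin{equation}\label{basic}
\sum_{|y|\le X}|U(y)|^2\le\frac{X^2}L\,\Sigma,
\end{equation}
where
\[
\Sigma=\sum_{\xi,\xi'\in\Xi}b(\xi)\overline{b(\xi')}\sum_{\eta\in\xi-\xi'+\cO_0}\Omega(X\ell_1(\eta))\,\Omega(X\ell_2(\eta)/L).
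\]
In every non-zero term,
\begin{equation}\label{box}
|\ell_0(\eta)|\le2P/X,\qquad|\ell_1(\eta)|\le1/X,\qquad|\ell_2(\eta)|\le L/X .
\end{equation}

\begin{lemma}\label{large}
If $|b(\xi)|\le1$, then $\sum_{|y|\le X}|U(y)|^2\ll P^5X^\ve D^{8/3}$.
\end{lemma}

\begin{proof}
Take $L=X$ in \eqref{basic}. By Lemma~\ref{spacing}, each $\xi$ admits $O(P^3D^{2/3})$ pairs $(\xi',\eta)$ satisfying \eqref{box}. Also $\#\Xi\ll P^2D^2X^{\ve-1}$.
\end{proof}

Most of our work goes into improving this bound when $D$ is close to $X^{3/2}$ and the coefficients are smooth.

\begin{proposition}\label{core}
Suppose in addition that $D\ge X^{3/2}/P$. Let $k\le P$ be a multiple of $q\Delta$. Let $\psi$ be a function of period $k$ with $|\psi|\le1$, supported on integers coprime to $q\Delta$. Let $\Phi$ be a smooth function supported in $[-P,P]\times[1,2]$, whose derivatives of order $i\ge0$ are $O_i(P^{i+1})$. Write $\Phi_1$ for its derivative in the first variable, and take
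\[
b(\xi)=\psi(d)\,\Phi_1(X\kappa,d/D).
\]
Then there are absolute constants $C,\delta_0>0$ such that
\[
\sum_{|y|\le X}|U(y)|^2\ll P^CX^{4-\delta_0}.
\]
\end{proposition}

We keep these hypotheses until the end of \S\ref{coreproof}. We will take $L=X^{\delta_1}$ for a small absolute $\delta_1>0$. If $P>L$, the proposition follows from Lemma~\ref{large}, so we assume that $P\le L$.

By the triangle inequality we may restrict $\Xi$ to those $\xi$ for which $\fc(d,\theta-\nu)$ is principal, with $\fc$ fixed. Using \eqref{units}, we then replace the sum over $(d,\nu)$ by a sum over $\alpha\in\cC$ with $n(\alpha)=1$, weighted by $V(\alpha)$. All conjugates of $\alpha$ have modulus $\asymp A$, where
\[
A=D^{1/3}.
\]
Both $A$ and $H$ lie within a factor $P^{O(1)}$ of $X^{1/2}$.

\subsection{Parametrising pairs of fractions}

\begin{lemma}\label{param}
Let $\xi$ be the primitive fraction attached to $(\alpha,h)$. Let $\alpha'\in\cC$ and $\gamma\in K$, and put $\xi'=\xi-\gamma/\alpha\alpha'$. Then $\fd'\xi'\subset\cO$ if and only if $\gamma\in\cO$, $c^2\mid\gamma\alpha^\#\alpha'^\#$, and
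\begin{equation}\label{lambda}
c^2h\alpha'=\lambda\alpha+cq\gamma Q(\alpha)
\end{equation}
for some $\lambda\in\cO$.
\end{lemma}

\begin{proof}
If $\fd'\xi'\subset\cO$, then $\gamma=\alpha'(\alpha\xi)-\alpha(\alpha'\xi')$ lies in $\cO$. So assume that $\gamma\in\cO$, and define $\lambda\in K$ by \eqref{lambda}. We argue one prime at a time.

Suppose that $p\mid\Delta$. Then $c/\alpha=\alpha^\#/d$ lies in $\cO_p$, and hence so does $\lambda$. Also $\xi\in\cO_p$. The condition at $p$ is therefore $\gamma/\alpha\alpha'\in\cO_p$, which says that $c^2$ divides $\gamma\alpha^\#\alpha'^\#$ in $\cO_p$.

Suppose that $p\nmid\Delta$. The condition is now $\alpha'\xi-\gamma/\alpha\in\cO_p$. If $p\nmid d$ it always holds, and $\lambda\in\cO_p$ as well. If $p\mid d$, then $c,q,t$ are $p$-adic units, and $\mu\equiv\mu(\nu)\bmod\alpha\cO_p$ for all $\mu\in\cO$. Hence
\[
\ell(\mu/\alpha)\equiv\mu(\nu)\,\ell(1/\alpha)=\mu(\nu)\frac{Q(\alpha)}{cd}\pmod{\Z_p}.
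\]
Comparison with \eqref{char} gives
\[
\frac1\alpha\equiv\frac{Q(\alpha)}{ct}\,\xi\pmod{\cO_p}.
\]
The annihilator of $\xi$ modulo $\cO_p$ is $\alpha\cO_p$. So the condition becomes $ct\alpha'\equiv\gamma Q(\alpha)\bmod\alpha\cO_p$. Since $qt\equiv h\bmod d$, this is equivalent to $\lambda\in\cO_p$.
\end{proof}

Under the conditions of the lemma, $\mu\mapsto e(\ell(\mu\xi'))$ is a character of the group $\cO/\fd'$, which has order $d'$. So $t'=d'\ell(\xi')$ is an integer, and so is
\begin{equation}\label{hprime}
h'=qt'+jd'=qd'\bigl(\kappa-\ell(\gamma/\alpha\alpha')\bigr).
\end{equation}
Suppose that $(d',q)=1$. If $(h',d')=1$, then $(t',d')=1$, which forces $1$ to have order $d'$ in $\cO/\fd'$. Thus the single condition $(h',d')=1$ expresses both that $n(\alpha')=1$ and that $\xi'$ is a primitive fraction of modulus $d'$. We need to write it in terms of $\alpha$ and $\lambda$.

\begin{lemma}\label{poly}
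There is a polynomial $R(\alpha,\lambda)$ in the six coordinates of $\alpha$ and $\lambda$, with integer coefficients depending on $c,q,\gamma$, such that $c^6h^2h'=R(\alpha,\lambda)$.
\end{lemma}

\begin{proof}
Put $\beta=\lambda\alpha+cq\gamma Q(\alpha)$. Substituting $\alpha'=\beta/c^2h$ in \eqref{hprime} gives
\[
c^6h^2h'=\frac{N\beta-cq\,\ell(\gamma\alpha^\#\beta^\#)}{N\alpha}.
\]
Write $\ell(\mu)=\sum_il_i\mu^{(i)}$, and allow the coordinates of $\alpha$ to be complex. On the plane $\alpha^{(1)}=0$, the second and third conjugates of $\alpha^\#$ vanish. There we have
\[
Q(\alpha)=l_1\alpha^{(2)}\alpha^{(3)},\qquad\beta^{(1)}=cq\gamma^{(1)}l_1\alpha^{(2)}\alpha^{(3)},
\]
so both terms of the numerator equal $\beta^{(1)}\beta^{(2)}\beta^{(3)}$. The same holds for the other two conjugates. The numerator is therefore divisible by the polynomial $N\alpha$. As this polynomial is primitive, the quotient has integer coefficients.
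\end{proof}

We now rewrite $\Sigma$. The terms with $\eta=0$ have $\xi=\xi'$, and contribute $\ll P^{O(1)}X^{2+\ve}$. In the other terms put $\eta=\gamma/\alpha\alpha'$. By \eqref{box} we have $0<|\gamma|\ll A^2L/X\ll L^2$.

For fixed $h$ and $\gamma$, define a smooth function on $K_\infty^2$ by
\[
G(\alpha,\alpha')=V(\alpha)V(\alpha')\,\Phi_1\Bigl(X\kappa,\frac dD\Bigr)\overline{\Phi_1\Bigl(X\kappa-\ell_0(u),\frac{d'}D\Bigr)}\,\Omega(\ell_1(u))\,\Omega\Bigl(\frac{\ell_2(u)}L\Bigr),
\]
where $d=N\alpha/c$, $d'=N\alpha'/c$, $\kappa=h/qd$ and $u=X\gamma/\alpha\alpha'$. From now on $\alpha'$ is regarded as a function of $(\alpha,\lambda)$ through \eqref{lambda}, and we put $G^*(\alpha,\lambda)=G(\alpha,\alpha')$. By Lemma~\ref{param}, the terms with $\eta\ne0$ sum to
\begin{equation}\label{off}
\sum_{0<|\gamma|\ll L^2}\ \sum_{0<|h|\le H}\ \sum_{\alpha,\lambda\in\cO}\psi(d)\overline{\psi(d')}\,G^*(\alpha,\lambda).
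\end{equation}
Here the inner sum is subject to
\begin{equation}\label{cond}
\alpha,\alpha'\in\fc,\qquad h\equiv jd\bmod q,\qquad(h,d)=1,\qquad c^2\mid\gamma\alpha^\#\alpha'^\#,
\end{equation}
and to the two further conditions $n(\alpha)=1$ and $(h',d')=1$.

\begin{lemma}\label{few}
Fix $h$, $\gamma$ and $\alpha\ne0$. The $\lambda\in\cO$ satisfying \eqref{cond} lie in at most $c$ classes modulo $h\cO$, and only $O(1)$ of them have $G^*(\alpha,\lambda)\ne0$.
\end{lemma}

\begin{proof}
By \eqref{lambda}, the class of $\lambda\alpha$ modulo $h$ is prescribed. The kernel of multiplication by $\alpha$ on $\cO/h\cO$ has order $\#\cO/(\alpha,h)$. This divides both $cd$ and $h^3$, and hence divides $c$. If $G^*\ne0$ then $|\alpha'/\alpha|\ll1$, so \eqref{lambda} confines $\lambda$ to a ball of radius $O(|h|)$.
\end{proof}

\subsection{Removing the coprimality conditions}
Let $r,r'$ be square-free and coprime to $\Delta$. Define a function $\chi=\chi_{h,\gamma,r,r'}$ on $\cO^2$ as follows. It equals $\psi(d)\overline{\psi(d')}$ if \eqref{cond} holds and
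\begin{equation}\label{cond2}
r\mid\alpha^\#,\qquad r'\mid d',\qquad p^{1+2v_p(h)}\mid R(\alpha,\lambda)\ \text{ for all }p\mid r',
\end{equation}
and it is zero otherwise. Here $v_p$ is the $p$-adic valuation.

\begin{lemma}\label{sieve}
We have
\[
\Sigma=\sum_{\substack{r\le L^6,\ r'\le L^{1/2}\\(rr',\Delta)=1}}\mu(r)\mu(r')\sum_{\gamma,h}\ \sum_{\alpha,\lambda\in\cO}\chi(\alpha,\lambda)G^*(\alpha,\lambda)+O(P^{O(1)}L^{1/2}X^{2+\ve}),
\]
with $\gamma$ and $h$ in the ranges of \eqref{off}.
\end{lemma}

\begin{proof}
In \eqref{off}, detect $(h',d')=1$ by $\sum_{r'\mid(h',d')}\mu(r')$. We count the terms with $r'>L^{1/2}$ by choosing $\alpha'$, $r'$ and $h'$ first. For each $\alpha'$ there are $O(X^\ve)$ values of $r'$, and then $O(1+HL^{-1/2})$ values of $h'$. At most $n(\alpha')$ characters of $\cO/\fd'$ take a given value at $1$, so there are at most $n(\alpha')$ choices for $\xi'$ modulo $\cO_0$.

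Since $\xi'+\eta$ is a primitive fraction, Lemma~\ref{spacing} and \eqref{box} leave $\ll P^{O(1)}L$ choices for $(\alpha,h,\gamma)$. By Lemma~\ref{cyclic}, these terms contribute
\[
\ll P^{O(1)}X^\ve LD(1+HL^{-1/2})\ll P^{O(1)}L^{1/2}X^{2+\ve}.
\]

In the remaining terms, Lemma~\ref{poly} shows that $r'\mid h'$ is equivalent to the last condition in \eqref{cond2}. That condition makes sense whether or not $n(\alpha)=1$. We now detect $n(\alpha)=1$ by $\sum_{r\mid n(\alpha)}\mu(r)$. By Lemma~\ref{cyclic}, there are $\ll X^\ve DL^{-6}$ pairs $(\alpha,r)$ with $r>L^6$. There are $O(L^6H)$ pairs $(\gamma,h)$. Lemma~\ref{few} then leaves $O(1)$ values of $\lambda$, each with $O(X^\ve)$ values of $r'$. So the terms with $r>L^6$ contribute $\ll P^{O(1)}X^{2+\ve}$.
\end{proof}

\section{Integral estimates}

In this section and the next, $0<|h|\le H$ and $0<|\gamma|\ll L^2$.

\begin{lemma}\label{decay}
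For $\zeta\in\R^6$ we have
\[
\widehat{G^*}(\zeta)\ll L^{O(1)}A^3|h|^3(1+|h||\zeta|)^{-7}.
\]
\end{lemma}

\begin{proof}
As a function of $(\alpha/A,\alpha'/A)$, the weight $G$ is supported in a fixed compact subset of $(K_\infty^\times)^2$. Its derivatives of order at most $7$ are $\ll L^{O(1)}$. For fixed $\alpha$, the change of variables \eqref{lambda} has Jacobian
\begin{equation}\label{jac}
\Bigl|\frac{\partial\lambda}{\partial\alpha'}\Bigr|=\frac{c^6|h|^3}{N\alpha}.
\end{equation}
So the support of $G^*$ has volume $O(A^3|h|^3)$.

On this support $|\lambda|\ll L^{O(1)}A$, and also $|h|\ll L^{O(1)}A$. The map $(\alpha,\lambda)\mapsto(\alpha/A,\alpha'/A)$ is quadratic, and its derivatives of order $i=1,2$ are therefore $\ll L^{O(1)}|h|^{-i}$. By the chain rule, the derivatives of $G^*$ of order $i\le7$ are $\ll L^{O(1)}|h|^{-i}$. The lemma follows on integrating by parts.
\end{proof}

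The next lemma is the only place where we use that $\Phi_1$ is a derivative. Estimating the integral trivially would give $|\gamma|^{-2}$ in place of $|\gamma|^{-3}$, and no saving in Proposition~\ref{core}.

\begin{lemma}\label{zero}
We have $\widehat{G^*}(0)\ll P^{O(1)}A^3|h|^3|\gamma|^{-3}$.
\end{lemma}

\begin{proof}
By \eqref{jac}, it suffices to show for each $\alpha$ that
\begin{equation}\label{inner}
\int G(\alpha,\alpha')\,d\alpha'\ll P^{O(1)}A^3|\gamma|^{-3}.
\end{equation}
We may assume that $|X\kappa|\le P$ and that all conjugates of $\alpha$ have modulus $\asymp A$. If $|\gamma|\ll P^2$ the bound is trivial, so suppose that $|\gamma|/P^2$ is large. Then $Y=|\gamma|X/A^2$ is large compared with $P$.

Change variables to $u=X\gamma/\alpha\alpha'$, with coordinates $u_i=\ell_i(u)$. This substitution preserves the multiplicative Haar measure of $K_\infty^\times$. Apart from a factor $\ll P^{O(1)}$ depending on $\alpha$, the integral becomes
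\[
\int\overline{\Phi_1(X\kappa-u_0,d'/D)}\,B(u)\,\Omega(u_1)\Omega(u_2/L)\,du,\qquad B(u)=V(\alpha')\Bigl|\frac{N\alpha'}{Nu}\Bigr|.
\]
We need only consider the region where $|u_0|\le2P$, $|u_1|\le1$, $d'\asymp D$ and $\alpha'$ lies in the support of $V$. There $|u|\asymp Y$, so the region has volume $O(PY)$.

Moreover $u=u_2+O(P)$ with $u_2$ real, so every conjugate of $u$ has modulus $\asymp Y$. It follows that
\[
B\ll A^3Y^{-3},\qquad\frac{\partial B}{\partial u_0}\ll A^3Y^{-4},\qquad\frac{\partial(d'/D)}{\partial u_0}\ll Y^{-1}.
\]
Consequently
\[
\overline{\Phi_1(X\kappa-u_0,d'/D)}\,B=-\frac{\partial}{\partial u_0}\Bigl(\overline{\Phi(X\kappa-u_0,d'/D)}\,B\Bigr)+O(P^{O(1)}A^3Y^{-4}).
\]
The first term on the right is the derivative of a smooth compactly supported function, and so integrates to zero over $u_0$. The second contributes $\ll P^{O(1)}A^3Y^{-3}$. This proves \eqref{inner}.
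\end{proof}

\section{Exponential sums}

Fix $r,r'$ as in Lemma~\ref{sieve}, and put $k'=c^4krr'\ll L^{O(1)}$. Write $|h|=h_1h_2$ with $h_1\mid k'^\infty$ and $(h_2,k')=1$.

We separate the conditions defining $\chi$ into those at primes dividing $k'$ and those at the other primes. This gives $\chi=\chi_1\chi_2$, where $\chi_2$ is the indicator function of
\begin{equation}\label{chi2}
(N\alpha,h_2)=1,\qquad\lambda\alpha+cq\gamma Q(\alpha)\equiv0\bmod h_2 .
\end{equation}
The function $\chi_1$ is bounded by $1$ and has period $k'h_1^2$. Indeed, at the primes dividing $k'$, the conditions and weights involve $\alpha'$ only through its integrality and its class modulo $c^2kr'$. By \eqref{lambda}, these are determined by $(\alpha,\lambda)$ modulo $c^4kr'h_1$. They also involve $\alpha$ modulo $k'h_1$, and $R(\alpha,\lambda)$ modulo $r'h_1^2$.

Thus $\chi$ has period $m=k'h_1|h|$. For $\bn\in\Z^6$ put
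\[
\widehat\chi(\bn)=m^{-6}\sum_{(\alpha,\lambda)\bmod m}\chi(\alpha,\lambda)\,e\Bigl(\frac{\bn\cdot(\alpha,\lambda)}m\Bigr).
\]

\begin{lemma}\label{expsum}
We have $\widehat\chi(0)\ll3^{\omega(r)}r^{-2}|h|^{-3}$. For $\bn\ne0$ we have
\[
\widehat\chi(\bn)\ll L|\bn|^{1/4}h_2^{-16/5}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemmas~\ref{cyclic} and~\ref{few}.

Let $\bn=(\bn_1,\bn_2)\ne0$. The conditions \eqref{chi2} determine
\[
\lambda\equiv-cq\gamma\alpha^\#Q(\alpha)\overline{N\alpha}\pmod{h_2}.
\]
By the Chinese remainder theorem, there is an integer $a$ coprime to $h_2$ such that $|\widehat\chi(\bn)|\le h_2^{-6}|\mathcal S|$, where
\[
\mathcal S=\sum_{\substack{\alpha\bmod h_2\\(N\alpha,h_2)=1}}e\Bigl(\frac{a\,\overline{N\alpha}\,\Psi(\alpha)}{h_2}\Bigr),\qquad
\Psi(\alpha)=(\bn_1\cdot\alpha)N\alpha-cq\,(\bn_2\cdot\gamma\alpha^\#)\,Q(\alpha).
\]

The quartic form $\Psi$ is not identically zero. This is clear if $\bn_2=0$. Otherwise $\bn_2\cdot\gamma\alpha^\#$ and $Q(\alpha)$ are non-zero quadratic forms, since the elements $\alpha^\#$ span $K$. The norm is a cubic form irreducible over $\Q$, so it does not divide their product. We can therefore choose $\alpha_0\in\cO$ with coordinates in $\{0,\dots,4\}$ such that
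\[
0<|\Psi(\alpha_0)|\ll q|\gamma||\bn|\ll L^3|\bn|.
\]
For every $\alpha$, the polynomial $\Psi(\alpha+T\alpha_0)$ has degree $4$ in $T$ and leading coefficient $\Psi(\alpha_0)$. By Lemma~\ref{kon}, the proportion of $\alpha$ for which a given positive integer $l$ divides $\Psi(\alpha)$ is $\ll(L^3|\bn|/l)^{1/4}$.

The phase in $\mathcal S$ is homogeneous of degree one. We multiply $\alpha$ by a unit of $\Z/h_2\Z$ and average over the units. This produces a Ramanujan sum, of modulus at most $(h_2,\Psi(\alpha))$. Hence
\[
|\mathcal S|\le\frac1{\varphi(h_2)}\sum_{\alpha\bmod h_2}(h_2,\Psi(\alpha))\ll\frac{h_2^3}{\varphi(h_2)}\sum_{l\mid h_2}l^{3/4}(L^3|\bn|)^{1/4}\ll L|\bn|^{1/4}h_2^{11/4+\ve}.
\]
Taking $\ve=1/20$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Proof of Proposition~\ref{core}}\label{coreproof}
By Poisson summation,
\[
\sum_{\alpha,\lambda\in\cO}\chi(\alpha,\lambda)G^*(\alpha,\lambda)=\widehat\chi(0)\widehat{G^*}(0)+\mathcal R,\qquad
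\mathcal R=\sum_{\bn\ne0}\widehat\chi(\bn)\widehat{G^*}(\bn/m).
\]
Lemmas~\ref{zero} and~\ref{expsum} give
\[
\widehat\chi(0)\widehat{G^*}(0)\ll P^{O(1)}3^{\omega(r)}r^{-2}A^3|\gamma|^{-3}.
\]
The sum of $|\gamma|^{-3}$ is $O(\log L)$, and the sum over $r$ converges. So these terms contribute $\ll P^{O(1)}L^{1/2}X^{2+\ve}$ to the expression in Lemma~\ref{sieve}.

By Lemmas~\ref{decay} and~\ref{expsum},
\[
\mathcal R\ll L^{O(1)}A^3|h|^3h_2^{-16/5}\sum_{\bn\ne0}|\bn|^{1/4}\Bigl(1+\frac{|\bn|}{k'h_1}\Bigr)^{-7}\ll L^{O(1)}A^3h_1^{10}|h|^{-1/5}.
\]
Lemma~\ref{few} and the bound for the zero frequency also give $\mathcal R\ll L^{O(1)}A^3$. A weighted geometric mean of these two bounds is
\[
\mathcal R\ll L^{O(1)}A^3h_1|h|^{-1/50}.
\]
There are $O(X^\ve)$ possible values of $h_1$. For each of them,
\[
\sum_{h_2\le H/h_1}h_1(h_1h_2)^{-1/50}\ll H^{49/50}.
\]
The number of triples $(\gamma,r,r')$ is $\ll L^{O(1)}$. The terms $\mathcal R$ therefore contribute $\ll L^{O(1)}X^{2-1/100+\ve}$ to $\Sigma$.

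Inserting these estimates in \eqref{basic}, we obtain
\[
\sum_{|y|\le X}|U(y)|^2\ll X^{4+\ve}\bigl(P^{O(1)}L^{-1/2}+L^{O(1)}X^{-1/100}\bigr).
\]
The proposition follows on taking $L=X^{\delta_1}$ with $\delta_1$ small enough. \qed

\subsection{The divisor sum}
Let $E=X^\sigma$, where $0<\sigma\le1/10$ is an absolute constant to be chosen. Divide $[1,X]$ into $O(E^2)$ intervals of length at most $X/E^2$. Let $J$ be one of them, and fix $y_0\in J$.

Choose a smooth function $w:\R\to[0,1]$ with $w^{(i)}\ll_iE^i$ and with the following two properties. It is supported on those $u\in[1/E,1]$ for which $|uX-\vartheta y_0|\ge X/E$ for every root $\vartheta$ of $F(T,1)$. It equals $1$ on $[0,1]$ outside $O(1)$ intervals of length $O(1/E)$. Put
\[
W(u,m)=2w(u)\,\phi\bigl(m|F(uX,y_0)|^{-1/2}\bigr).
\]
This function vanishes unless $m\ll X^{3/2}$, and its $i$-th derivative in $u$ is $O_i(E^i)$.

If $y\in J$ and $w(x/X)\ne0$, then $|F(x,y_0)|\gg(X/E)^3$ and $F(x,y)/F(x,y_0)=1+O(1/E)$. Hence \eqref{hyp} and Lemma~\ref{series} give
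\begin{equation}\label{diff}
\begin{split}
&S(y;X)-M(y;X)\\
&\quad=\sum_m\Bigl(\sum_{x:\ m\mid F(x,y)}W\Bigl(\frac xX,m\Bigr)-\frac{X\varrho_y(m)}m\int W(u,m)\,du\Bigr)+O\Bigl(\frac{X^{1+\ve}}E\Bigr).
\end{split}
\end{equation}

\subsubsection*{Common factors with $y$}
Write $m=m_1d$ with $m_1\mid(\Delta y)^\infty$ and $(d,\Delta y)=1$. If $m_1>E$, then $m_1$ has a divisor $m'$ with $E<m'\le X$: either a prime factor exceeding $E$, or a divisor in $(E,E^2]$. There are $O(X^\ve)$ possibilities for $m'$. By Lemma~\ref{kon}, each divides $F(x,y)$ for $O(XE^{-1/3})$ integers $x\le X$. Also $\varrho_y(m_1)/m_1\ll E^{-1/3}$. So the terms with $m_1>E$ contribute $O(X^{1+\ve}E^{-1/3})$ to both parts of \eqref{diff}.

For $m_1\le E$ put $q=a_0m_1$. We express $d\mid F(x,y)$ through the congruences $a_0x\equiv\nu y\bmod d$, and replace $\varrho_y(d)$ by $\varrho(d)$. We then write
\[
\mathbf 1_{(d,\Delta y)=1}=\mathbf 1_{(d,q\Delta)=1}\sum_{m_2\mid(d,y)}\mu(m_2).
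\]
The congruence still implies $d\mid F(x,y)$, and it now forces $m_2\mid x$. Also $\sum_{m_2\mid d,\ d\ll X^{3/2}}3^{\omega(d)}/d\ll X^\ve/m_2$. So the terms with $m_2>E$ contribute $O(X^{1+\ve}/E)$ to both parts. It follows that
\begin{equation}\label{reduce}
|S(y;X)-M(y;X)|\le\sum_{m_1,m_2\le E}\ \sum_{a\bmod m_1}|\cE(y)|+O(X^{1+\ve}E^{-1/3})
\end{equation}
for $y\in J$, where
\[
\cE(y)=\sum_{\substack{m_2\mid d\\(d,q\Delta)=1}}\ \sum_{\nu}\Bigl(\sum_{\substack{x\equiv a\bmod m_1\\a_0x\equiv\nu y\bmod d}}W\Bigl(\frac xX,m_1d\Bigr)-\frac X{m_1d}\int W(u,m_1d)\,du\Bigr)
\]
and $\nu$ runs over the roots of $f$ modulo $d$. For fixed $J,m_1,m_2,a$, this expression is defined for every integer $y$.

\subsubsection*{Poisson summation}
Let $\widehat W$ be the Fourier transform of $W$ in its first variable. Then
\[
\cE(y)=\sum_{\substack{m_2\mid d\\(d,q\Delta)=1}}\frac X{m_1d}\sum_\nu\sum_{h\ne0}\widehat W\Bigl(\frac{a_0Xh}{qd},m_1d\Bigr)e\Bigl(\frac{ah\overline d}{m_1}\Bigr)e\Bigl(\frac{h\overline q\nu y}d\Bigr).
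\]
Replace $(d,h)$ by $(gd,gh)$, where now $(h,d)=1$ and $(g,q\Delta)=1$. By Hensel's lemma, each root of $f$ modulo $d$ has $\prod_{p\mid g,\,p\nmid d}\varrho(p)$ lifts modulo $gd$. Accordingly we put
\[
\psi(d)=3^{-\omega(g)}\,\mathbf 1_{m_2\mid gd}\,\mathbf 1_{(d,q\Delta)=1}\prod_{p\mid g,\ p\nmid d}\varrho(p).
\]
This function is bounded by $1$ and has period $k=gm_2q\Delta$. We sort the terms by the class $j\bmod q$ with $h\equiv jd\bmod q$. The first exponential is then constant.

Next we insert a smooth partition of unity $\sum_Dw_2(d/D)=1$, where $w_2$ is supported in $[1,2]$ and $D\ge1/2$ runs over powers of $\sqrt2$. Let $w_1$ be smooth, supported in $[-1,1]$, and equal to $1$ on $[-1/2,1/2]$. Define
\[
\Phi(v,v')=w_1\Bigl(\frac v{E^2}\Bigr)\frac{w_2(v')}{v'}\int W(u,m_1gDv')\frac{e(-a_0uv)}{-2\pi ia_0u}\,du .
\]
Since $W$ vanishes for $u<1/E$, every derivative of $\Phi$ is $O(E)$.

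The $v$-derivative of the integral is $\widehat W(a_0v,m_1gDv')$. By repeated integration by parts, this derivative and the integral itself are $O_i(E(E/|v|)^i)$ for every $i$. The cut-off $w_1$ therefore introduces a negligible error, and we obtain
\begin{equation}\label{toU}
|\cE(y)|\le\sum_{j\bmod q}\ \sum_{\substack{g,\,D\\gD\ll X^{3/2}}}\frac{3^{\omega(g)}X}{gD}\,|U(y)|+O(1).
\end{equation}
Here $U$ has coefficients $b(\xi)=\psi(d)\Phi_1(X\kappa,d/D)$.

\subsubsection*{Conclusion}
We may assume that $\delta_0\le1$. Put $\sigma_1=\delta_0/(C+3)$. If $D\le X^{3/2-\sigma_1}$, we apply Lemma~\ref{large} with $P=E^2$. Otherwise $g\ll X^{\sigma_1}$, and Proposition~\ref{core} applies with $P\asymp E^2X^{\sigma_1}$. In both cases,
\[
\sum_{|y|\le X}|U(y)|^2\ll E^{O(1)}D^2X^{1-\sigma_1/2}.
\]
By \eqref{toU} and Cauchy's inequality, $\sum_{y\le X}|\cE(y)|\ll E^{O(1)}X^{2-\sigma_1/5}$. We insert this in \eqref{reduce} and sum over the intervals $J$, to get
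\[
\sum_{y\le X}|S(y;X)-M(y;X)|\ll E^{O(1)}X^{2-\sigma_1/5}+X^{2+\ve}E^{-1/3}.
\]
Theorem~\ref{main} follows on choosing $\sigma$ small enough. \qed

\subsection{Proof of Corollary~\ref{primes}}
We restrict the sum in Theorem~\ref{main} to primes. Uniformly for $1\le y\le X$, we have
\[
\int_0^X\log|F(x,y)|\,dx=3X\log X+O(X).
\]
By Lemma~\ref{series}, replacing $c_i(p)$ by $c_i$ therefore costs $O(X^{7/4+\ve})$. This proves the first formula. Its main term is $3c_1X\pi(X)\log X+O(X\pi(X))$, and the second formula follows from the prime number theorem. \qed

\end{document}
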